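\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\one{\mathbf 1}
\newcommand\HS{\mathrm{HS}}
\newcommand\cU{\mathcal U}
\newcommand\cP{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Zeros of the Selberg zeta function near the line $\Re(s)=\delta/2$ for infinite area hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

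\begin{abstract}
Let $X$ be a non-elementary convex cocompact hyperbolic surface of infinite area whose limit set has dimension $\delta$. In a vertical strip, the Selberg zeta function $Z_X$ has $O(T^\delta)$ zeros with $|\Im(s)-T|\le1$. The known improvements of this bound stop strictly to the right of the line $\Re(s)=\delta/2$, on which the zeros have been conjectured to concentrate. We show (in Theorem~\ref{thm:main}) that for every $\eta>0$ there is $\varepsilon>0$ such that, for large $T$, at most $\eta T^\delta$ of these zeros satisfy $\Re(s)\ge\delta/2-\varepsilon$. It follows (in Corollary~\ref{cor:main}) that there is no such surface for which the fractal Weyl conjecture and the concentration conjecture are both true.
\end{abstract}

\section{Introduction}

Let $X=\Gamma\backslash\mathbb H^2$ be an orientable hyperbolic surface of finite type without cusps. The lengths $\ell(\gamma)$ of its closed geodesics are recorded by a single function of a complex variable.

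\begin{definition}
The Selberg zeta function is the entire function given for $\Re(s)>1$ by
$$
Z_X(s)=\prod_{n=0}^\infty\prod_\gamma\bigl(1-e^{-(s+n)\ell(\gamma)}\bigr),
$$
where $\gamma$ runs over the oriented primitive closed geodesics.
\end{definition}

When $X$ is compact, all non-real zeros lie on the line $\Re(s)=\frac12$ \cite{S56}. From now on we assume that $X$ has infinite area and that $\Gamma$ is non-elementary, so that the limit set $\Lambda$ has dimension $\delta\in(0,1)$. The non-real zeros are then the non-real resonances of the Laplacian \cite{PP01}, and there are no zeros with $\Re(s)>\delta$.

Borthwick's computations \cite{B14} revealed a great deal of structure in the zero set. The chains of zeros which he found were explained, for degenerating surfaces and in ranges of heights depending on the degeneration, by Weich \cite{W15}, Pollicott and Vytnova \cite{PV}, and Li, Matheus, Pan and Tao \cite{LMPT}. This paper is about the opposite regime, in which the surface is fixed and the height tends to infinity.

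\begin{notation}
Counting zeros with multiplicity, we put
\begin{align*}
M_X(\sigma,T)&=\#\{s: Z_X(s)=0,\ \Re(s)\ge\sigma,\ |\Im(s)-T|\le1\},\\
N_X(\sigma,T)&=\#\{s: Z_X(s)=0,\ \Re(s)\ge\sigma,\ |\Im(s)|\le T\}.
\end{align*}
\end{notation}

Guillop\'e, Lin and Zworski \cite{GLZ} proved that $M_X(\sigma,T)=O(T^\delta)$, and hence $N_X(\sigma,T)=O(T^{1+\delta})$, for every $\sigma$. There are two well known predictions about the bulk of the zeros. The first is that this bound has the right order. The second is that the zeros concentrate near $\Re(s)=\delta/2$, which would then be the analogue of Selberg's line. See Lu, Sridhar and Zworski \cite{LSZ}, Conjectures 5 and 7 in Zworski's survey \cite{Z17}, and the discussion in \cite[\S1]{LMPT}. We take both in a weak form.

\begin{conjecture}[Fractal Weyl law]\label{conj:W}
There is $\sigma$ with $\limsup_{T\to\infty}T^{-1-\delta}N_X(\sigma,T)>0$.
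\end{conjecture}

\begin{conjecture}[Concentration]\label{conj:C}
Whenever $\sigma<\sigma'<\delta/2$, we have
$$N_X(\sigma,T)-N_X(\sigma',T)=o(T^{1+\delta}).$$
\end{conjecture}

By the upper bound, Conjecture~\ref{conj:C} holds as soon as, in each strip containing the line $\Re(s)=\delta/2$, the proportion of zeros in any neighbourhood of that line tends to one.

The same line appears in the conjecture of Jakobson and Naud \cite{JN12} that $\delta/2$ is the infimum of those $\sigma$ for which $N_X(\sigma,T)$ is bounded. It is also where the known density theorems end. Naud \cite{N14} obtained a power saving for each $\sigma>\delta/2$. Dyatlov \cite{D19} proved that $M_X(\sigma,T)=O(T^{2(\delta-\sigma)+\epsilon})$ in this range, and the exponents have been lowered by Cunningham \cite{C26} and Soares \cite{So23,So26}. All these savings vanish at $\sigma=\delta/2$. Our main result reaches the line and a neighbourhood of it.

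\begin{thm}\label{thm:main}
For every non-elementary convex cocompact hyperbolic surface $X$ of infinite area,
$$
\lim_{\varepsilon\to0^+}\ \limsup_{T\to\infty}\ \frac{M_X(\delta/2-\varepsilon,T)}{T^\delta}=0 .
$$
In particular $M_X(\delta/2,T)=o(T^\delta)$.
\end{thm}

\begin{cor}\label{cor:main}
For every such surface, exactly one of Conjectures~\ref{conj:W} and~\ref{conj:C} is true. Moreover, if $N_X(\sigma,T)\ge cT^{1+\delta}$ for some $\sigma$, some $c>0$ and all large $T$, then
$$
\lim_{\varepsilon\to0^+}\ \limsup_{T\to\infty}\ \frac{N_X(\delta/2-\varepsilon,T)}{N_X(\sigma,T)}=0 .
$$
\end{cor}

Thus, if there are as many zeros as the fractal Weyl law predicts, then every limiting distribution of their real parts gives zero mass to $\delta/2$. This contrasts with the compact case. It also contrasts with damped waves on a compact manifold with ergodic geodesic flow, where almost all eigenfrequencies approach one line \cite{Sj00}.

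\begin{rem}
We do not decide which of the two conjectures fails, and we obtain no rate in $\varepsilon$. The theorem is compatible with the Jakobson--Naud conjecture. It is also compatible with a limiting density of real parts which peaks at $\delta/2$, as the histograms in \cite{B14} suggest. What it rules out is an atom.
\end{rem}

Here is the idea of the proof. On the line $\Re(s)=\delta/2$, the iterates of the transfer operator have squared Hilbert--Schmidt norm of order $T^\delta$, with neither growth nor decay. We show that this norm is eventually carried by a vanishing proportion of the singular values, much as a critical branching process dies out while its mean stays constant. If it were not so, the strict concavity of $\log\det$ would force different branches of the operator to be nearly orthogonal on a large subspace (Section~\ref{s:sv}). This is impossible, because a typical branch overlaps the others by a definite amount on every scale (Section~\ref{s:fourier}). Weyl's inequality then bounds the number of zeros (Section~\ref{s:zeros}).

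Several ingredients have precedents. The kernel $|x-y|^{-2iT}$ and the iteration of transfer operators up to a stopping time come from the work of Dyatlov--Zahl \cite{DZa} and Dyatlov--Zworski \cite{DZw} on the fractal uncertainty principle. A logarithmic divergence is used to exclude Fourier frames in \cite{ILLW}. The use of equidistributed contraction ratios as a substitute for a random dilation is familiar from Hochman--Shmerkin \cite{HS}.

\section{The zeta function and the limit set}

We write $\lesssim$ and $\asymp$ for inequalities with constants depending only on $\Gamma$ and its Schottky data. Fourier transforms are $\widehat\lambda(\xi)=\int e^{-i\xi x}d\lambda(x)$.

\subsection{Schottky groups}

The group $\Gamma$ is a Schottky group \cite[Chapter 15]{B16}. This means that there are an alphabet of $2g\ge4$ letters with a fixed point free involution $a\mapsto\bar a$, discs $D_a\subset\bbC$ centred on $\bbR$ with disjoint closures, and generators $\gamma_a=\gamma_{\bar a}^{-1}$ mapping the exterior of $D_{\bar a}$ onto $D_a$. Let $I_a=\overline{D_a}\cap\bbR$.

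All words $\alpha=a_1\dots a_n$ are reduced, that is, $a_{j+1}\ne\bar a_j$. We identify $\alpha$ with the map $\gamma_{a_1}\cdots\gamma_{a_n}$, whose derivative is $\alpha'$ and whose inverse is $\bar\alpha=\bar a_n\dots\bar a_1$. We write $\alpha\to\beta$ if $\alpha\beta$ is reduced, and we put $I_\alpha=\gamma_{a_1}\cdots\gamma_{a_{n-1}}(I_{a_n})$, so that $I_{\alpha\beta}=\alpha(I_\beta)$. Capital letters $A,B,J$ will also denote words.

Let $\mu$ be the Patterson--Sullivan probability measure on $\Lambda$, normalized so that $\mu(\alpha E)=\int_E(\alpha')^\delta d\mu$. The following facts are standard; see \cite[\S2]{BD17} and \cite[Chapters 14, 15]{B16}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] $\mu([x-r,x+r])\asymp r^\delta$ for $x\in\Lambda$ and $0<r\le1$, and $\mu(I_\alpha)\asymp|I_\alpha|^\delta$.
\item[(b)] If $\alpha\to b$, then $\alpha'\asymp|I_\alpha|$ and $|\alpha''|\lesssim\alpha'$ on $I_b$. The pole of $\alpha$ lies in $I_{\bar\alpha}$, and $|I_{\bar\alpha}|\asymp|I_\alpha|$.
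\item[(c)] $|I_{\alpha\beta}|\asymp|I_\alpha||I_\beta|$ and $\dist(I_\alpha,\Lambda\setminus I_\alpha)\gtrsim|I_\alpha|$. If $\alpha$ has $n$ letters, then $e^{-Cn}\le|I_\alpha|\le Ce^{-n/C}$.
\end{enumerate}
\end{lemma}

In particular, a point belongs to $O(\log(2r_2/r_1))$ intervals $I_\alpha$ with $r_1\le|I_\alpha|\le r_2$.

\begin{notation}
For small $r>0$, let $\cP(r)$ be the set of words $\alpha$ with $|I_\alpha|\le r$ which have no proper prefix with this property. The corresponding intervals partition $\Lambda$ and have length $\asymp r$. We denote by $\mu_\alpha$ the probability measure on $[0,1]$ obtained by normalizing $\mu|_{I_\alpha}$ and applying the increasing affine map $I_\alpha\to[0,1]$.
\end{notation}

The measures $\mu_\alpha$ satisfy the first estimate in Lemma~\ref{lem:basic}(a) on their supports, uniformly in $\alpha$. Majorizing $\one_{[-R,R]}$ by a Gaussian, we deduce that
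\begin{equation}\label{eq:frostman}
\int_{-R}^R|\widehat{p\mu_\alpha}(\xi)|^2d\xi\lesssim R^{1-\delta}\qquad\text{for } R>0 \text{ and functions } |p|\le1 .
\end{equation}

\subsection{Transfer operators}

The transfer operator is
$$
\mathcal L_sf(z)=\sum_{a\to b}\gamma_a'(z)^sf(\gamma_az),\qquad z\in D_b .
$$
It is of trace class on the Bergman space of $\bigcup_a D_a$, and $Z_X(s)=\det(1-\mathcal L_s)$ \cite[Theorem 15.10]{B16}. It also acts on $C^1(\bigcup_a I_a)$.

We use three further published results. The first is the Dolgopyat estimate for Schottky groups.

\begin{thm}[Naud \cite{N05}]\label{thm:naud}
There is $C$ such that $\|\mathcal L^n_{\delta+i\omega}\|_{C^1\to C^1}\le C|\omega|^Ce^{-n/C}$ for all $n\ge1$ and all real $\omega$ with $|\omega|\ge C$.
\end{thm}

The second is the renewal theorem in the non-lattice case, which applies by Theorem~\ref{thm:naud}. We state it as a weak convergence of measures.

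\begin{thm}[after Lalley \cite{L89}]\label{thm:lalley}
There is a positive continuous function $\varrho$ on $\Lambda$ such that, for $z\in\Lambda\cap I_b$ and $f\in C_c(\Lambda\times\bbR)$,
$$
\lim_{u\to\infty}e^{-\delta u}\sum_{\alpha\to b}f\bigl(\alpha z,\,u+\log\alpha'(z)\bigr)=\varrho(z)\iint f(x,w)e^{-\delta w}\,d\mu(x)\,dw .
$$
\end{thm}

The third is the bound on the additive energy of $\delta$-regular measures with $0<\delta<1$. Its constants depend only on $\delta$ and the regularity constant.

\begin{thm}[Dyatlov--Zahl \cite{DZa}; see also Cladek--Tao \cite{CT}]\label{thm:energy}
There is $\kappa\in(0,\delta)$ such that, for all words $\alpha$ and all $r>0$,
$$
\mu_\alpha^{\otimes4}\{|x_1+x_2-x_3-x_4|\le r\}\lesssim r^{\delta+3\kappa}.
$$
\end{thm}

\section{Fourier transforms of the Patterson--Sullivan measure}\label{s:fourier}

The mean size of $|\widehat\mu_B(\xi)|^2$ is $|\xi|^{-\delta}$. We need to know that this mean is also seen when $\xi$ is sampled along a typical dilate of the limit set. This is not automatic, since $|\widehat\mu_B|^2$ might live on a sparse set which most dilates avoid.

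\subsection{Coarse scales}

Mean square asymptotics of the following kind go back to Strichartz \cite{St90}.

\begin{lemma}\label{lem:coarse}
There are constants $c_B\asymp1$ such that, for every real $\psi\in C_c^\infty(0,\infty)$,
$$
R^\delta\int|\widehat\mu_B(R\xi)|^2\psi(\xi)\,d\xi-c_B\int\xi^{-\delta}\psi(\xi)\,d\xi\longrightarrow0
$$
as $R\to\infty$, uniformly in the word $B$.
\end{lemma}

\begin{proof}
We first show that there is $c_*>0$ such that, for $f\in C_c(\Lambda\times(0,\infty))$,
\begin{equation}\label{eq:corr}
R^\delta\iint f(y,R|y-y'|)\,d\mu(y)d\mu(y')\longrightarrow c_*\iint f(y,v)v^{\delta-1}d\mu(y)\,dv .
\end{equation}
Fix $k$. For large $R$, the smallest interval containing a contributing pair $y,y'$ has the form $I_{\alpha\beta}$, where $\beta$ has $k$ letters. Thus $(y,y')=(\alpha z,\alpha z')$, where $(z,z')$ belongs to the set $\Sigma_\beta$ of pairs in $\Lambda\cap I_\beta$ lying in different intervals $I_{\beta a}$. On $\Sigma_\beta$ we have $|z-z'|\asymp|I_\beta|$.

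Fix $z_\beta\in\Lambda\cap I_\beta$ and write $\alpha'(z_\beta)=e^w/R$. Then $y=\alpha z_\beta+O_f(1/R)$. Up to factors $1+O(|I_\beta|)$, we have $R|y-y'|=e^w|z-z'|$ and $d\mu(y)d\mu(y')=R^{-2\delta}e^{2\delta w}d\mu(z)d\mu(z')$. Apply Theorem~\ref{thm:lalley} with $u=\log R$ to the sum over $\alpha$. We find that every limit point of the left side of \eqref{eq:corr} equals
$$
\Bigl(\sum_\beta\varrho(z_\beta)\iint_{\Sigma_\beta}\frac{d\mu(z)d\mu(z')}{|z-z'|^\delta}\Bigr)\iint f(y,v)v^{\delta-1}d\mu(y)\,dv
$$
up to an error which tends to zero as $k\to\infty$. The bracket is $\asymp\sum_\beta|I_\beta|^\delta\asymp1$. Letting $k\to\infty$ along a subsequence on which it converges gives \eqref{eq:corr}.

Let $b$ be the last letter of $B$. Then $\mu_B$ is the image of $p_B\mu|_{I_b}$ under a map $g_B$, where $p_B$ and $g_B'$ are $\asymp1$ and uniformly Lipschitz. The first term in the lemma equals
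$$
R^\delta\iint_{I_b\times I_b}\Re\widehat\psi\bigl(R|g_B(y)-g_B(y')|\bigr)\,p_B(y)p_B(y')\,d\mu(y)d\mu(y').
$$
By Lemma~\ref{lem:basic}(a), the pairs with $R|y-y'|\notin[1/M,M]$ contribute $O_\psi(M^{-\delta})$. On the remaining range the integrand is $p_B(y)^2\,\Re\widehat\psi(g_B'(y)R|y-y'|)+o(1)$. These functions of $(y,R|y-y'|)$ form a precompact family. So \eqref{eq:corr} gives, uniformly in $B$, the limit
$$
c_*\int_{I_b}p_B^2(g_B')^{-\delta}d\mu\cdot\int_0^\infty\Re\widehat\psi(v)\,v^{\delta-1}dv .
$$
The last integral is $\int\xi^{-\delta}\psi(\xi)d\xi$ times $\int_0^\infty v^{\delta-1}\cos v\,dv$. This constant is positive because $0<\delta<1$.
\end{proof}

\subsection{Fine scales}

The next lemma says that $|\widehat\mu_B|^2d\xi$ is spread, inside every interval, like a measure of dimension at least $1-\delta+\kappa$.

\begin{lemma}\label{lem:spread}
Let $Q\ge1$, and let an interval $U$ of length $H$ be divided into intervals $P$ of length $\lesssim H/Q$. Put $w_U(\xi)=(1+\dist(\xi,U)/H)^{-4}$. Then
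$$
\sum_P\Bigl(\int_P|\widehat\mu_B|^2\Bigr)^2\lesssim Q^{\delta-\kappa-1}\Bigl(\int|\widehat\mu_B|^2w_U\Bigr)^2 .
$$
\end{lemma}

\begin{proof}
If $Y$ is the $r$-neighbourhood of $\supp\mu_\alpha$ and $r\le1$, then $\one_Y\lesssim r^{-\delta}\mu_\alpha*\one_{[-2r,2r]}$. Theorem~\ref{thm:energy} therefore gives $\|\one_Y*\one_Y\|_2^2\lesssim r^{3}r^{-3(\delta-\kappa)}$.

Now let $Y$ be the intersection of the $H^{-1}$-neighbourhood of $\supp\mu_B$ with an interval of length $Q/H$. Then
$$
\|\one_Y*\one_Y\|_2^2\lesssim H^{-3}Q^{3(\delta-\kappa)} .
$$
This is trivial if $H\le1$. Otherwise we cover the relevant part of $\supp\mu_B$ by $O(1)$ rescaled intervals $I_\alpha$ of length $\asymp\min(Q/H,1)$ and rescale the previous bound. For $g$ supported in $Y$, the inequalities of H\"older and Young now give
\begin{equation}\label{eq:L4}
\|g*g\|_2^2\le\|\one_Y*\one_Y\|_2^{2/3}\,\bigl\||g|^{3/2}*|g|^{3/2}\bigr\|_2^{4/3}\lesssim H^{-1}Q^{\delta-\kappa}\|g\|_2^4 .
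\end{equation}

Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and $\supp\widehat\psi\subset[-1,1]$. Define $g$ by $\widehat g(\xi)=\widehat\mu_B(\xi)\psi((\xi-\xi_U)/H)$, where $\xi_U\in U$. It is supported in the $H^{-1}$-neighbourhood of $\supp\mu_B$, and $\|g\|_2^2\lesssim\int|\widehat\mu_B|^2w_U$. Write $g^*(x)=\overline{g(-x)}$. Using the Fej\'er kernel as a majorant, we get
$$
\sum_P\Bigl(\int_P|\widehat\mu_B|^2\Bigr)^2\le\iint_{|\xi-\xi'|\lesssim H/Q}|\widehat g(\xi)|^2|\widehat g(\xi')|^2\lesssim\frac HQ\int_{|v|\le Q/H}|g*g^*(v)|^2dv .
$$
Cut $g=\sum g_n$ along consecutive intervals of length $Q/H$. Only the terms $g_n*g_{n'}^*$ with $|n-n'|\le1$ contribute to the last integral. By Plancherel and \eqref{eq:L4}, each has $L^2$ norm $\lesssim(H^{-1}Q^{\delta-\kappa})^{1/2}\|g_n\|_2\|g_{n'}\|_2$. Hence the integral is $\lesssim H^{-1}Q^{\delta-\kappa}\|g\|_2^4$, as required.
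\end{proof}

We call $\phi\in C^2(I_b)$ \emph{admissible} if $|\phi|,|\phi''|\le C_1$ and $C_1^{-1}\le|\phi'|\le C_1$, where $C_1$ is a large constant depending only on $\Gamma$. Small pieces of $\phi_*\mu$ have, on average, almost the best possible Fourier decay.

\begin{lemma}\label{lem:pieces}
There is $\epsilon_0\in(0,1)$ with the following property. Let $\Omega$ be large, $Q=\Omega^{\epsilon_0}$ and $\ell=Q/\Omega$. Let $\phi$ be admissible, and for $\gamma\in\cP(\ell)$ with $I_\gamma\subset I_b$ put $\nu_\gamma=\phi_*(\mu|_{I_\gamma})/\mu(I_\gamma)$. Then
$$
\sum_\gamma\mu(I_\gamma)|\widehat\nu_\gamma(\omega)|^2\lesssim Q^{-\delta}\log Q\qquad\text{for }\Omega/2\le|\omega|\le2\Omega .
$$
\end{lemma}

\begin{proof}
Let $n=\lceil C_2\log Q\rceil$. For $z\in I_c$, let $\pi_z$ be the measure on $\bbR$ with a mass $\alpha'(z)^\delta$ at the point $\log|(\phi\circ\alpha)'(z)|$ for each word $\alpha\to c$ of $n$ letters beginning with $b$. Its total mass is $O(1)$, and
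$$
\widehat\pi_z(-\omega')=\mathcal L^n_{\delta+i\omega'}\bigl(\one_{I_b}|\phi'|^{i\omega'}\bigr)(z).
$$
By Theorem~\ref{thm:naud} we can fix $C_2$ so that $\int_{-Q^2}^{Q^2}|\widehat\pi_z|\lesssim1$. Integrating the Fej\'er kernel against $\pi_z$, we obtain
\begin{equation}\label{eq:smooth}
\pi_z([v,v+Q^{-2}])\lesssim Q^{-2}\qquad\text{for all }v .
\end{equation}

If $\epsilon_0$ is small, every $\gamma\in\cP(\ell)$ splits as $\gamma=\alpha\beta$, where $\alpha$ has $n$ letters and
$$
\ell\lesssim|I_\beta|\le\ell Q^{C_3}\le Q^{-2}.
$$
Fix $z_\beta\in I_\beta$. On $I_\beta$, the phase $\omega\,\phi\circ\alpha$ differs from its linearization at $z_\beta$ by $O(\Omega\ell|I_\beta|)=O(1/Q)$. The density $(\alpha')^\delta$ is constant there up to a factor $1+O(1/Q)$. Hence
$$
|\widehat\nu_\gamma(\omega)|^2\le G_\beta\bigl(\log|(\phi\circ\alpha)'(z_\beta)|\bigr)+O(1/Q),\qquad G_\beta(v)=|\widehat\mu_\beta(\omega|I_\beta|e^v)|^2 .
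$$
The values of $v$ which occur lie in an interval of bounded length on which $|\omega||I_\beta|e^v\asymp Q$. On that interval $|G_\beta'|\lesssim Q$, and $\int G_\beta\lesssim Q^{-\delta}$ by \eqref{eq:frostman}. By \eqref{eq:smooth}, the integral of $G_\beta$ over it with respect to $\pi_{z_\beta}$ is $\lesssim Q^{-\delta}+Q^{-1}$.

Finally, $\mu(I_\gamma)\asymp\alpha'(z_\beta)^\delta\mu(I_\beta)$, and the sum of $\mu(I_\beta)$ over the possible $\beta$ is $O(\log Q)$.
\end{proof}

\begin{prop}\label{prop:sample}
As $R\to\infty$, uniformly in $B$ and in admissible $\phi$,
$$
\int_0^1\Bigl|\int_{I_b}\Bigl(R^\delta\bigl|\widehat\mu_B(Re^{u+\phi(z)})\bigr|^2-c_Be^{-\delta(u+\phi(z))}\Bigr)d\mu(z)\Bigr|\,du\longrightarrow0 .
$$
\end{prop}

\begin{proof}
Fix $\chi\in C_c^\infty(\bbR;[0,1])$ equal to $1$ on $[-C_1,C_1+1]$, and put
$$
m(w)=\chi(w)R^\delta|\widehat\mu_B(Re^w)|^2,\qquad m_\infty(w)=c_B\chi(w)e^{-\delta w}.
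$$
Let $\nu=(-\phi)_*(\mu|_{I_b})$. We must show that $(m-m_\infty)*\nu\to0$ in $L^1[0,1]$. Let $k$ be a Schwartz function such that $\widehat k=1$ on $[-1,1]$ and $\supp\widehat k\subset[-2,2]$. Put $k_\Omega(w)=\Omega k(\Omega w)$ and $k^\circ_\Omega=k_\Omega-k_{\Omega/2}$. We claim that, for large $\Omega$ and uniformly in $R$,
\begin{equation}\label{eq:LP}
\|k^\circ_\Omega*m*\nu\|_1\lesssim\Omega^{-\epsilon_0\kappa/3}.
\end{equation}

Write $\nu=\sum\mu(I_\gamma)\nu_\gamma$ as in Lemma~\ref{lem:pieces}, applied to $-\phi$. Cut $\supp\chi$ into intervals $V$ of length $\ell$, and put $m_V=m\one_V$. The map $w\mapsto Re^w$ sends $V$ to an interval $U$ of length $\asymp R\ell$. Let $M_V=R^{\delta-1}\int|\widehat\mu_B|^2w_U$. Then $\|m_V\|_1\lesssim M_V$. Also $\sum_VM_V\lesssim1$, by \eqref{eq:frostman} and the bound $\sum_Uw_U(\xi)\lesssim(1+|\xi|/R)^{-3}$. Dividing $V$ into intervals $P$ of length $\asymp1/\Omega$ and using Lemma~\ref{lem:spread}, we have
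$$
\int_{-2\Omega}^{2\Omega}|\widehat m_V|^2\lesssim\|k_{2\Omega}*m_V\|_2^2\lesssim\Omega\sum_P\Bigl(\int_Pm\Bigr)^2\lesssim\ell^{-1}Q^{\delta-\kappa}M_V^2 .
$$
Together with Lemma~\ref{lem:pieces} and Plancherel, this gives
$$
\sum_\gamma\mu(I_\gamma)\|k^\circ_\Omega*m_V*\nu_\gamma\|_2^2\lesssim\ell^{-1}Q^{-\kappa}(\log Q)M_V^2 .
$$
Since $m_V*\nu_\gamma$ is supported in an interval of length $O(\ell)$ and $\Omega\ell=Q$,
$$
\|k^\circ_\Omega*m_V*\nu_\gamma\|_1\lesssim\ell^{1/2}\|k^\circ_\Omega*m_V*\nu_\gamma\|_2+Q^{-1}M_V .
$$
Summing over $\gamma$ with the Cauchy--Schwarz inequality, and then over $V$, proves \eqref{eq:LP}.

Summing \eqref{eq:LP} dyadically, we get $\|(m-k_\Omega*m)*\nu\|_1\lesssim\Omega^{-\epsilon_0\kappa/3}$. For fixed $\Omega$ the functions $k_\Omega*(m-m_\infty)$ are equicontinuous, and by Lemma~\ref{lem:coarse} they tend to zero locally uniformly as $R\to\infty$. Finally $k_\Omega*m_\infty\to m_\infty$ uniformly as $\Omega\to\infty$. We let $R\to\infty$ and then $\Omega\to\infty$.
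\end{proof}

\subsection{A logarithmic divergence}

For probability measures $\lambda,\lambda'$ on $[0,1]$, $\tau\ge2$ and integers $n\ge0$, define
\begin{equation}\label{eq:W}
W_n(x)=W_n(x;\tau,\lambda,\lambda')=\tau^\delta\int\Bigl|\int y^ne^{-i\tau(x-x')y}d\lambda'(y)\Bigr|^2d\lambda(x').
\end{equation}

\begin{prop}\label{prop:log}
There is $c_0>0$ such that the following hold, uniformly for $\lambda=\mu_A$, $\lambda'=\mu_B$ and $x\in\supp\mu_A$.
\begin{enumerate}
\item[(a)] $\int_R^{2R}W_n(x)\,d\tau/\tau\lesssim\log R$ for all $n\ge0$ and $R\ge2$.
\item[(b)] The set of $\tau\in[R,2R]$ with $W_0(x)\le2c_0\log\tau$ has measure $o(R)$ as $R\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:frostman}, the integral in (a) is $\lesssim\int\min(R^\delta,|x-x'|^{-\delta})\,d\mu_A(x')\lesssim\log R$.

For (b), let $x_0\in\Lambda\cap I_A$ correspond to $x$. Let $A=A_0,A_1,\dots$ be the successive extensions of $A$ with $x_0\in I_{A_j}$. Choose letters $b_j$ with $A_j\to b_j$ and $A_jb_j\ne A_{j+1}$. The intervals $I_{A_jb_j}$ are disjoint. By Lemma~\ref{lem:basic}, the functions
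$$
\phi_j(z)=\log\bigl(|A_j(z)-x_0|/|I_{A_jb_j}|\bigr),\qquad z\in I_{b_j},
$$
are admissible; this is what determines $C_1$. Put $R_j=R|I_{A_jb_j}|/|I_A|$ and $\tau=Re^u$. The points $x'$ coming from $I_{A_jb_j}$ contribute
$$
\asymp\int_{I_{b_j}}R_j^\delta\bigl|\widehat\mu_B(R_je^{u+\phi_j(z)})\bigr|^2d\mu(z)
$$
to $W_0(x)$. There are $\asymp\log R$ indices with $R_j\ge\sqrt R$. For each of them, Proposition~\ref{prop:sample} shows that the contribution is $\gtrsim1$ outside a set of $u\in[0,\log2]$ whose measure is $o(1)$, uniformly in $j$. By Markov's inequality, outside a set of measure $o(1)$ at least half of these indices contribute $\gtrsim1$.
\end{proof}

\section{Estimating singular values}\label{s:sv}

\begin{notation}
For a word $A$ with first letter $b$, let $F_A\colon L^2(I_A,\mu)\to L^2(\Lambda\setminus I_b,\mu)$ be the operator with kernel $T^{\delta/2}|x-y|^{-2iT}$. For $t\ge1$ and $T$ large compared with $t$, put
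$$
\Delta_T(t)=T^{-\delta}\sum_{A\in\cP(t/T)}\log\det(1+F_A^*F_A).
$$
\end{notation}

Since $\sum_A\|F_A\|_\HS^2\le T^\delta$, we have $0\le\Delta_T(t)\le1$. The main estimate of the paper is the following.

\begin{thm}\label{thm:deg}
$\displaystyle\lim_{t\to\infty}\limsup_{T\to\infty}\Delta_T(t)=0$.
\end{thm}

\subsection{An obstruction to orthogonality}

For $0<\eta\le\frac12$, and with $W_n$ as in \eqref{eq:W}, set
$$
\Phi_\eta(\tau,\lambda,\lambda')=\int\Bigl[\Bigl(2-\frac{W_0}{c_0\log\tau}\Bigr)_++\sum_{n\ge1}\eta^n\Bigl(1+\frac{W_n}{\log\tau}\Bigr)+\frac{W_0}{\eta\log^2\tau}\Bigr]d\lambda .
$$
This function is jointly continuous for the weak topology on measures. Proposition~\ref{prop:log} shows that
\begin{equation}\label{eq:Phi}
\limsup_{R\to\infty}\ \sup_{A,B}\int_R^{2R}\Phi_\eta(\tau,\mu_A,\mu_B)\frac{d\tau}\tau\lesssim\eta .
\end{equation}

\begin{lemma}\label{lem:model}
Let $F\colon L^2(\lambda)\to L^2(\lambda')$ have kernel $\tau^{\delta/2}e^{-i\tau xy}$. Partition $\supp\lambda$ into finitely many Borel sets $Y_j$ of diameter at most $\eta/\tau$. Let $G_j=F\one_{Y_j}C_j$, where the $C_j$ are any operators of norm at most $1$, and let $E=\sum_jG_jG_j^*$. Then
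$$
\tr E\lesssim\eta\|E\|_\HS^2+\tau^\delta\,\Phi_\eta(\tau,\lambda,\lambda').
$$
\end{lemma}

\begin{proof}
Let $S=FF^*$ and $e_x(y)=e^{-i\tau xy}$. Then $\|S^{1/2}(y^ne_x)\|^2=W_n(x)$ and $\|S\|_\HS^2=\tau^\delta\int W_0\,d\lambda$. Put $m_j=\tau^\delta\lambda(Y_j)$ and fix $x\in Y_j$. Taylor expansion of the kernel at $x$ writes $G_j$ as a sum of rank one operators,
$$
G_j=\sum_{n\ge0}(y^ne_x)\otimes l_n,
$$
where the $l_n$ are linear functionals with $\|l_n\|\le\eta^n\sqrt{m_j}$. Therefore
\begin{align*}
\|G_j\|_\HS&\le\|l_0\|+\sqrt{m_j}\sum_{n\ge1}\eta^n,\\
\sqrt{W_0(x)}\,\|l_0\|&\le\|S^{1/2}G_j\|_\HS+\sqrt{m_j}\sum_{n\ge1}\eta^n\sqrt{W_n(x)} .
\end{align*}
If $W_0(x)\ge c_0\log\tau$, we combine these two inequalities. Otherwise we use $\|G_j\|_\HS^2\le m_j$. Since $\sum_{n\ge1}\eta^n\le1$, in both cases
$$
\|G_j\|_\HS^2\lesssim\frac{\tr(SG_jG_j^*)}{\log\tau}+m_j\Bigl[\Bigl(2-\frac{W_0(x)}{c_0\log\tau}\Bigr)_++\sum_{n\ge1}\eta^n\Bigl(1+\frac{W_n(x)}{\log\tau}\Bigr)\Bigr].
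$$
Now average over $x\in Y_j$ with respect to $\lambda$, sum over $j$, and use
\[
\frac{\tr(SE)}{\log\tau}\le\eta\|E\|_\HS^2+\frac{\|S\|_\HS^2}{\eta\log^2\tau}.\qedhere
\]
\end{proof}

\subsection{Proof of the singular value estimate}

\begin{proof}[Proof of Theorem~\ref{thm:deg}]
We shall show that $\Delta_T(t)$ is non-increasing in $t$, and that for each $\eta\in(0,\frac12]$ there are $K>1$ and $t_0$ such that
\begin{equation}\label{eq:rec}
\Delta_T(t)^2\lesssim\eta+K^\delta\bigl(\Delta_T(t)-\Delta_T(Kt)\bigr)\qquad\text{for }t\ge t_0,\ T\ge T_0(\eta,t).
\end{equation}
Adding \eqref{eq:rec} over $t=t_0K^j$, $0\le j<n$, gives $\limsup_T\Delta_T(t_0K^n)^2\lesssim\eta+K^\delta/n$. This implies the theorem.

\medskip\noindent\emph{Step 1: strict concavity.}
Let $K>1$ and $A\in\cP(Kt/T)$. Let $J$ run over the words of $\cP(t/T)$ with $I_J\subset I_A$. Their number $p$ is $O(K^\delta)$. Put
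$$
G_J=F_J(1+F_J^*F_J)^{-1/2},\qquad E_A=\sum_JG_JG_J^* .
$$
Let $O_A$ be the self-adjoint block operator with entries $G_J^*G_{J'}$ for $J\ne J'$ and with zero diagonal. Then
$$
\det(1+F_A^*F_A)=\det(1+O_A)\prod_J\det(1+F_J^*F_J).
$$
We have $\tr O_A=0$. Since $\|G_J\|\le1$, the eigenvalues of $O_A$ lie in $(-1,p]$, where $\log(1+x)\le x-x^2/(2+2p)$. Hence $\log\det(1+O_A)\le-\|O_A\|_\HS^2/(2+2p)$, which proves monotonicity. Moreover
$$
\|E_A\|_\HS^2=\sum_{J,J'}\|G_J^*G_{J'}\|_\HS^2\le\|F_A\|_\HS^2+\|O_A\|_\HS^2,
$$
so that
\begin{equation}\label{eq:EHS}
T^{-\delta}\sum_A\|E_A\|_\HS^2\lesssim1+K^\delta\bigl(\Delta_T(t)-\Delta_T(Kt)\bigr).
\end{equation}
The inequality $\log(1+x)\le x/\sqrt{1+x}$ for $x\ge0$ gives $\log\det(1+F_J^*F_J)\le\|F_J\|_\HS\|G_J\|_\HS$. By Cauchy--Schwarz,
\begin{equation}\label{eq:Etr}
\Delta_T(t)^2\le T^{-\delta}\sum_A\tr E_A .
\end{equation}

\medskip\noindent\emph{Step 2: localization.}
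Let $c$ be a small constant, and let $B\in\cP(c\eta/t)$ have a different first letter from $A$. Write $x=x_A+|I_A|\tilde x$ and $y=y_B+|I_B|\tilde y$, where $x_A,y_B$ are the left endpoints of $I_A,I_B$. Up to a function of $x$ and a function of $y$, the phase $-2T\log|x-y|$ on $I_A\times I_B$ equals
$$
-\tau_{AB}\,\tilde x\tilde y+O\bigl(\tau_{AB}(|I_A|+|I_B|)\bigr),\qquad\tau_{AB}=\frac{2T|I_A||I_B|}{(x_A-y_B)^2}\asymp c\eta K .
$$
In the variable $\tilde x$, the intervals $I_J$ have length $O(1/K)$. We fix $c$, depending only on $\Gamma$, so that this length is at most $\eta/\tau_{AB}$. We take $K$ large enough that $\tau_{AB}\ge2$.

Note that $T^\delta\mu(I_A)\mu(I_B)\asymp\tau_{AB}^\delta$. So, after the changes of variable and multiplication by unimodular functions, $\one_{I_B}F_A$ is a constant $\asymp1$ times the operator $F$ of Lemma~\ref{lem:model} for $(\tau_{AB},\mu_A,\mu_B)$. The error in this identification is $O_K(1/t+t/T)$ in Hilbert--Schmidt norm. Apply the lemma with the contractions $(1+F_J^*F_J)^{-1/2}$. If $t$ and $T/t$ are large in terms of $K$ and $\eta$, we get
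$$
\tr(\one_{I_B}E_A\one_{I_B})\lesssim\eta\|\one_{I_B}E_A\one_{I_B}\|_\HS^2+T^\delta\mu(I_A)\mu(I_B)\bigl(\Phi_\eta(\tau_{AB},\mu_A,\mu_B)+\eta\bigr).
$$
On summing over $B$, the traces add up to $\tr E_A$, and the squared norms add up to at most $\|E_A\|_\HS^2$. For fixed $t$ there are finitely many $B$. In view of \eqref{eq:EHS} and \eqref{eq:Etr}, the estimate \eqref{eq:rec} will follow if we show that, for $K$ large in terms of $\eta$ alone and for each fixed $t$ and $B$,
\begin{equation}\label{eq:equi}
\limsup_{T\to\infty}\sum_A\mu(I_A)\,\Phi_\eta(\tau_{AB},\mu_A,\mu_B)\lesssim\eta .
\end{equation}

\medskip\noindent\emph{Step 3: equidistribution of $\tau_{AB}$.}
Fix $k$ and write $A=\alpha\beta$, where $\beta$ has $k$ letters. Choose $z_\beta\in\Lambda\cap I_\beta$. Define $u$ by $e^{-u}=Kt/(T|I_\beta|)$, and put $x=\alpha z_\beta$ and $w=u+\log\alpha'(z_\beta)$. Then $|w|\lesssim1$ and $\mu(I_A)\asymp|I_\beta|^\delta e^{-\delta u}$. By Lemma~\ref{lem:basic}(b),
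$$
\tau_{AB}=\frac{2Kt|I_B|\,e^w}{(x-y_B)^2}\bigl(1+O(|I_\beta|)\bigr),
$$
and the weak distance between $\mu_A$ and $\mu_\beta$ tends to zero uniformly as $k\to\infty$. By uniform continuity of $\Phi_\eta$, for large $k$ we may drop the factor $1+O(|I_\beta|)$ and replace $\mu_A$ by $\mu_\beta$, at a total cost of $\eta$.

Now majorize the restriction $|w|\lesssim1$ by a continuous cutoff, and apply Theorem~\ref{thm:lalley} to the sum over $\alpha$. The left side of \eqref{eq:equi} is
$$
\lesssim\eta+\sum_\beta|I_\beta|^\delta\int_{\tau\asymp\eta K}\Phi_\eta(\tau,\mu_\beta,\mu_B)\frac{d\tau}\tau .
$$
Since $\sum_\beta|I_\beta|^\delta\lesssim1$, \eqref{eq:equi} follows from \eqref{eq:Phi}.
\end{proof}

\section{Results on the zero set}\label{s:zeros}

It remains to bound the number of zeros in terms of $\Delta_T$. We realize the zeros in a window as the eigenvalues of one linear operator.

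\begin{prop}\label{prop:count}
If $\eta>0$ is small, $L\ge L_0(\eta)$ and $T\ge T_0(\eta,L)$, then
$$
M_X\Bigl(\frac\delta2-\frac1L,\,T\Bigr)\lesssim\bigl(\eta+\eta^{-3}\Delta_T(\eta e^L)\bigr)^{1/2}\,T^\delta .
$$
\end{prop}

\begin{proof}
Put $s_0=\delta/2+iT$, $h=1/T$, $\sigma=e^{-L}$ and $t=\eta/\sigma\ge1$.

\medskip\noindent\emph{Step 1: a space of solutions.}
Let $\rho$ be a zero of order $m$. Consider the germs $v(s)$, meromorphic at $\rho$ with values in the Bergman space, for which $(1-\mathcal L_s)v(s)$ is holomorphic. By the Gohberg--Sigal factorization \cite{GS}, their principal parts form a space of dimension $m$. Each principal part determines, and is determined by, the function
$$
f(z,r)=\operatorname{Res}_{s=\rho}\,e^{(s-s_0)r}v(s)(z),\qquad z\in\textstyle\bigcup_aI_a,\quad r\in\bbR .
$$
This function is analytic in $z$ and is an exponential polynomial in $r$. It satisfies
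\begin{equation}\label{eq:renew}
f(z,r)=\sum_{a\to b}\gamma_a'(z)^{s_0}f\bigl(\gamma_az,\,r+\log\gamma_a'(z)\bigr),\qquad z\in I_b .
\end{equation}
Let $\mathcal V$ be the span of these functions over all the zeros being counted. Its dimension is $d=M_X(\delta/2-1/L,T)$.

Fix $\psi\in C_c^\infty(-\frac1{10},\frac1{10})$ with $\psi\ge0$ and $\int\psi=1$. Define $\cU\colon\mathcal V\to\mathcal V$ by
$$
\cU f(z,r)=\int\psi(r')f(z,r+L+r')\,dr' .
$$
This amounts to multiplying $v(s)$ by a holomorphic scalar function. So the eigenvalues of $\cU$ are the numbers $e^{(\rho-s_0)L}\int\psi(r')e^{(\rho-s_0)r'}dr'$. Since $|\rho-s_0|\le2$, each has modulus at least $e^{-1}(2-e^{1/5})>\frac14$.

\medskip\noindent\emph{Step 2: a norm.}
For a large integer $r_0$, fixed below, give $\mathcal V$ the Hilbert norm
$$
\|f\|^2=T^\delta\int_\Lambda\int_{-1}^1\int_0^{r_0}\bigl(|f|^2+|h\partial_zf|^2\bigr)(x+h\theta,r)\,dr\,d\theta\,d\mu(x).
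$$
It is a norm by analyticity. Through $f\mapsto(f,h\partial_zf)$ we regard $\mathcal V$ as a subspace of the space $\mathcal H$ of $\bbC^2$-valued functions of $(x,\theta,r)$ which are square integrable for this measure.

For $y\in\Lambda$, let $\|f\|_y^2$ be the same integral restricted to $|x-y|\le h/2$. By Lemma~\ref{lem:basic}(a) and the one-dimensional Sobolev inequality, for $z,z'$ within $h/2$ of $y$ we have
\begin{equation}\label{eq:sob}
\|f(z,\cdot)\|_{L^2[0,r_0]}\lesssim\|f\|_y,\qquad\|f(z,\cdot)-f(z',\cdot)\|_{L^2[0,r_0]}\lesssim\Bigl(\frac{|z-z'|}h\Bigr)^{1/2}\|f\|_y .
\end{equation}

For a letter $b$ and an integer $0\le j<r_0$, let $\mathcal Y=\mathcal Y_{b,j}$ be the set of words $\gamma\to b$ with $\max_{I_b}\gamma'\le e^{r_0/2-j-L}$ which have no proper suffix with this property. On $I_b$ we have $|\log\gamma'-(r_0/2-j-L)|\le C_0$, where $C_0$ depends only on $\Gamma$. We fix $r_0\ge2C_0+4$. Iterating \eqref{eq:renew} until each word reaches $\mathcal Y$, we obtain, for $z\in I_b$ and $j\le r<j+1$,
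\begin{equation}\label{eq:U}
\cU f(z,r)=\sum_{\gamma\in\mathcal Y}\gamma'(z)^{s_0}\int_0^{r_0}\psi\bigl(r'-r-L-\log\gamma'(z)\bigr)f(\gamma z,r')\,dr' .
\end{equation}

We record some properties of $\mathcal Y$. On $I_b$ we have $\gamma'\asymp\sigma$. The intervals $I_{\bar\gamma}$ are disjoint, avoid $I_b$ and have length $\asymp\sigma$, so $\#\mathcal Y\lesssim\sigma^{-\delta}$. The intervals $I_{\gamma b}$ have length $\asymp\sigma$ and therefore bounded overlap. For large $T$ it follows that
\begin{equation}\label{eq:overlap}
\sum_{\gamma\in\mathcal Y}\|f\|_{\gamma x}^2\lesssim\|f\|^2,\qquad x\in\Lambda\cap I_b .
\end{equation}

\medskip\noindent\emph{Step 3: a small part and a Hilbert--Schmidt part.}
Write $\cU=\cU_1+\cU_2$ as operators $\mathcal V\to\mathcal H$. Here $\cU_2f$ consists of those terms of $h\partial_z\cU f$ in which the derivative falls on $f(\gamma z,r')$. With $q(z)=\int_0^{r_0}|h\partial_zf(z,r')|^2dr'$, Cauchy--Schwarz gives
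$$
|\cU_2f(x,\theta,r)|^2\lesssim\sigma^2\sum_{\gamma\in\mathcal Y}q(\gamma(x+h\theta)).
$$
We integrate, substituting $\gamma(x+h\theta)=\gamma x+h\theta'$ and then $x'=\gamma x$. These substitutions cost factors $O(\sigma^{-1})$ and $O(\sigma^{-\delta})$. By bounded overlap, $\|\cU_2\|^2\lesssim\sigma^{1-\delta}$. Thus $\|\cU_2\|\le\frac1{30}$ for large $L$.

With $z=x+h\theta$, the other part has the form
$$
\cU_1f(x,\theta,r)=\sigma^{\delta/2}\sum_{\gamma\in\mathcal Y}\gamma'(z)^{iT}\int_0^{r_0}p_\gamma(z,r,r')f(\gamma z,r')\,dr',
$$
where the $\bbC^2$-valued functions $p_\gamma$ are uniformly bounded and uniformly Lipschitz in $(z,r)\in I_b\times[j,j+1)$. By \eqref{eq:sob}, \eqref{eq:overlap} and Cauchy--Schwarz, the map $f\mapsto\cU_1f(x,\theta,r)$ has norm $O(1)$ at every point. Integrating the square of this norm, we find
\begin{equation}\label{eq:U1}
\|\cU_1\|_\HS^2\lesssim T^\delta .
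\end{equation}

\medskip\noindent\emph{Step 4: factorization through the $F_J$.}
For $J\in\cP(t/T)$ choose $x_J\in\Lambda\cap I_J$. Cut $[-1,1]\times[0,r_0)$ into $O(\eta^{-2})$ boxes $\square$ with sides at most $\eta$, each inside one strip $j\le r<j+1$. Mark a point $(\theta_\square,r_\square)$ in each.

Let $x\in\Lambda\cap I_J$ and $(\theta,r)\in\square$. Then $|z-x_J|\le2th$ and $|\gamma z-\gamma x_J|\lesssim\eta h$. We make three replacements in $\cU_1f$.

First, we replace $f(\gamma z,\cdot)$ by $f(\gamma x_J,\cdot)$. By \eqref{eq:sob} the error is $O(\sqrt\eta\,\|f\|_{\gamma x_J})$ in $L^2[0,r_0]$. Second, we replace $p_\gamma(z,r,r')$ by $p_\gamma(x_J,r_\square,r')$, with error $O(\eta)$ for large $T$. Third, for every $y\in I_{\bar\gamma}$ we have
\begin{equation}\label{eq:phase}
\gamma'(z)^{iT}=\gamma'(x_J+h\theta_\square)^{iT}\,|x_J-y|^{2iT}\,|x-y|^{-2iT}+O(\eta),
\end{equation}
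and we replace $\gamma'(z)^{iT}$ by the $\mu$-average over $y\in I_{\bar\gamma}$ of the main term. To check \eqref{eq:phase}, let $y'=\gamma^{-1}(\infty)-h\theta$. Then
$$
\frac{\gamma'(z)}{\gamma'(x_J+h\theta)}=\frac{|x_J-y'|^2}{|x-y'|^2}.
$$
As $|y-y'|\lesssim\sigma$, changing $y'$ to $y$ changes $T$ times the logarithm of this ratio by $O(T\cdot th\cdot\sigma)=O(\eta)$. Changing $\theta$ to $\theta_\square$ changes $T\log\gamma'(x_J+h\theta)$ by $O(\eta)$.

Call the resulting operator $\cU_0$. The argument which gave \eqref{eq:U1} now gives
\begin{equation}\label{eq:U10}
\|\cU_1-\cU_0\|_\HS^2\lesssim\eta T^\delta .
\end{equation}
On $I_J\times\square$ we have
$$
\cU_0f(x,\theta,r)=\int_{\Lambda\setminus I_b}|x-y|^{-2iT}g_{J,\square}(y)\,d\mu(y),
$$
where $g_{J,\square}$ depends linearly on $f$ and is $O(\sigma^{-\delta/2}\|f\|_{\gamma x_J})$ on $I_{\bar\gamma}$. The point $\gamma x_J$ lies in $I_{\gamma J}$, which has length $\asymp\eta h$. So, for a given box, only $O(\eta^{-\delta})$ pairs $(\gamma,J)$ have $\gamma x_J$ within $h$ of a given point of $\Lambda$. Hence
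$$
\sum_J\|g_{J,\square}\|_{L^2(\mu)}^2\lesssim\sum_{J,\gamma}\|f\|_{\gamma x_J}^2\lesssim\eta^{-\delta}\|f\|^2 .
$$
It follows that $\cU_0$ is an operator of norm $O(\eta^{-\delta/2})$, followed by the direct sum of $O(\eta^{-2})$ copies of the transpose of $\bigoplus_JF_J$, followed by an isometry. The number of singular values of $\bigoplus_JF_J$ which are $\gtrsim\eta^{\delta/2}$ is $O(\eta^{-\delta}\Delta_T(t)T^\delta)$. So $\cU_0$ has $O(\eta^{-3}\Delta_T(t)T^\delta)$ singular values larger than $\frac1{30}$.

\medskip\noindent\emph{Step 5: Weyl's inequality.}
By \eqref{eq:U10}, the operator $\cU_1-\cU_0$ has $O(\eta T^\delta)$ singular values larger than $\frac1{30}$, and $\cU_2$ has none. Therefore the number $k$ of singular values of $\cU$ larger than $\frac1{10}$ satisfies
$$
k\lesssim\bigl(\eta+\eta^{-3}\Delta_T(t)\bigr)T^\delta .
$$
Each singular value of $\cU$ exceeds the corresponding one of $\cU_1$ by at most $\frac1{30}$. The sum of the moduli of the eigenvalues of $\cU$ is at most the sum of its singular values, so
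$$
\frac d4\le\frac d{10}+\sqrt k\,\|\cU_1\|_\HS .
$$
The proposition follows from \eqref{eq:U1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a small $\eta>0$, use Theorem~\ref{thm:deg} to choose $L\ge L_0(\eta)$ with $\limsup_T\Delta_T(\eta e^L)\le\eta^4$. By Proposition~\ref{prop:count}, for every $\varepsilon\le1/L$,
\[
\limsup_{T\to\infty}T^{-\delta}M_X(\delta/2-\varepsilon,T)\lesssim\sqrt\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The zero set is symmetric under complex conjugation. Summing Theorem~\ref{thm:main} over unit windows therefore gives
$$
\lim_{\varepsilon\to0^+}\limsup_{T\to\infty}T^{-1-\delta}N_X(\delta/2-\varepsilon,T)=0 .
$$
This proves the second assertion. If Conjecture~\ref{conj:C} holds, we take $\sigma'=\delta/2-\varepsilon$ and let $\varepsilon\to0$. We get $N_X(\sigma,T)=o(T^{1+\delta})$ for every $\sigma$, so Conjecture~\ref{conj:W} fails. Conversely, if Conjecture~\ref{conj:W} fails, then Conjecture~\ref{conj:C} holds trivially.
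\end{proof}

\begin{thebibliography}{99}

\bibitem{B14} Borthwick,~D. Distribution of resonances for hyperbolic surfaces. Exp. Math. 23 (2014), 25--45.

\bibitem{B16} Borthwick,~D. \emph{Spectral theory of infinite-area hyperbolic surfaces.} Second edition, Birkh\"auser, 2016.

\bibitem{BD17} Bourgain,~J. and Dyatlov,~S. Fourier dimension and spectral gaps for hyperbolic surfaces. Geom. Funct. Anal. 27 (2017), 744--771.

\bibitem{CT} Cladek,~L. and Tao,~T. Additive energy of regular measures in one and higher dimensions, and the fractal uncertainty principle. Ars Inven. Anal. (2021), Paper No.~1.

\bibitem{C26} Cunningham,~T. Improved fractal Weyl bounds matching improved spectral gaps for hyperbolic surfaces and open quantum maps. arXiv:2602.20392.

\bibitem{D19} Dyatlov,~S. Improved fractal Weyl bounds for hyperbolic manifolds. With an appendix by D.~Borthwick, S.~Dyatlov and T.~Weich. J. Eur. Math. Soc. 21 (2019), 1595--1639.

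\bibitem{DZa} Dyatlov,~S. and Zahl,~J. Spectral gaps, additive energy, and a fractal uncertainty principle. Geom. Funct. Anal. 26 (2016), 1011--1094.

\bibitem{DZw} Dyatlov,~S. and Zworski,~M. Fractal uncertainty for transfer operators. Int. Math. Res. Not. (2020), 781--812.

\bibitem{GS} Gohberg,~I.~C. and Sigal,~E.~I. An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e. Math. USSR Sb. 13 (1971), 603--625.

\bibitem{GLZ} Guillop\'e,~L., Lin,~K.~K. and Zworski,~M. The Selberg zeta function for convex co-compact Schottky groups. Comm. Math. Phys. 245 (2004), 149--176.

\bibitem{HS} Hochman,~M. and Shmerkin,~P. Local entropy averages and projections of fractal measures. Ann. of Math. 175 (2012), 1001--1059.

\bibitem{ILLW} Iosevich,~A., Lai,~C.-K., Liu,~B. and Wyman,~E. Fourier frames for surface-carried measures. Int. Math. Res. Not. (2022), 1644--1665.

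\bibitem{JN12} Jakobson,~D. and Naud,~F. On the critical line of convex co-compact hyperbolic surfaces. Geom. Funct. Anal. 22 (2012), 352--368.

\bibitem{L89} Lalley,~S.~P. Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits. Acta Math. 163 (1989), 1--55.

\bibitem{LMPT} Li,~J., Matheus,~C., Pan,~W. and Tao,~Z. Selberg, Ihara and Berkovich. arXiv:2412.20754.

\bibitem{LSZ} Lu,~W.~T., Sridhar,~S. and Zworski,~M. Fractal Weyl laws for chaotic open systems. Phys. Rev. Lett. 91 (2003), 154101.

\bibitem{N05} Naud,~F. Expanding maps on Cantor sets and analytic continuation of zeta functions. Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 116--153.

\bibitem{N14} Naud,~F. Density and location of resonances for convex co-compact hyperbolic surfaces. Invent. Math. 195 (2014), 723--750.

\bibitem{PP01} Patterson,~S.~J. and Perry,~P.~A. The divisor of Selberg's zeta function for Kleinian groups. Duke Math. J. 106 (2001), 321--390.

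\bibitem{PV} Pollicott,~M. and Vytnova,~P. Zeros of the Selberg zeta function for symmetric infinite area hyperbolic surfaces. arXiv:2204.08218.

\bibitem{S56} Selberg,~A. Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series. J. Indian Math. Soc. 20 (1956), 47--87.

\bibitem{Sj00} Sj\"ostrand,~J. Asymptotic distribution of eigenfrequencies for damped wave equations. Publ. Res. Inst. Math. Sci. 36 (2000), 573--611.

\bibitem{So23} Soares,~L. Improved fractal Weyl bounds for convex cocompact hyperbolic surfaces and large resonance-free regions. arXiv:2301.03023.

\bibitem{So26} Soares,~L. Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay. arXiv:2610.17276.

\bibitem{St90} Strichartz,~R.~S. Fourier asymptotics of fractal measures. J. Funct. Anal. 89 (1990), 154--187.

\bibitem{W15} Weich,~T. Resonance chains and geometric limits on Schottky surfaces. Comm. Math. Phys. 337 (2015), 727--765.

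\bibitem{Z17} Zworski,~M. Mathematical study of scattering resonances. Bull. Math. Sci. 7 (2017), 1--85.

\end{thebibliography}
\end{document}
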